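\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Qab}{\Q^{\rm ab}}
\newcommand{\hF}{\widehat F}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
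\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title[Quadratic forms over cyclotomic fields]{Quadratic forms over $\Q^{\rm ab}(C)$ and intersections of two quadrics over cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Artin's conjecture that $\Qab$ is a $C_1$ field predicts that the function field of a curve over $\Qab$ has $u$-invariant $4$, and that period and index agree for its Brauer classes of $2$-power order. We prove both statements. It follows that an intersection of two quadrics in $\P^n$ over any number field contains a linear space of dimension $r$ over a cyclotomic extension as soon as $n\geq 2r+4$, which is the best possible bound.

The proof starts from a totally real point on a Weil restriction and descends along a tower of quadratic extensions. Each step is carried out on a curve of genus one over a totally real field. On that curve we produce a point over a cyclotomic extension by means of Heegner points and theta series modulo $2$.
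\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

E.~Artin conjectured that the field $\Qab$ generated by the roots of unity is $C_1$. Lang proved the local counterpart in 1952 \cite{La52}. For smooth complete intersections, Artin's conjecture would follow from the conjecture of Colliot-Th\'el\`ene and Sansuc, extended by Colliot-Th\'el\`ene to all dimensions, that the Brauer--Manin obstruction controls the Hasse principle on rationally connected varieties (see \cite{Kan87}). It can be seen as the part of that conjecture which remains once the local and reciprocity conditions have been removed by adjoining roots of unity.

If $\Qab$ is $C_1$, then any field $\cK$ of transcendence degree $1$ over $\Qab$ is $C_2$. Quadratic forms in $5$ variables over $\cK$ are then isotropic, and period equals index in the $2$-primary part of $\Br(\cK)$. By the theorem of Amer and Brumer, the case of the forms $f+tg$ is a statement about intersections of two quadrics $X\subset\P^n$.

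In 1987, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CTSaSD87} proved the Hasse principle for smooth $X$ when $n\geq 8$. Heath-Brown \cite{HB18} reached $n=7$ in 2018, and Colliot-Th\'el\`ene \cite{CT24} gave a proof based on the conics in $X$. In 2026, Wei \cite{Wei26} extended that method to $n=6$. These theorems provide cyclotomic points for $n\geq 6$.

In 2004, Colliot-Th\'el\`ene and Madore \cite{CTM04} constructed a smooth $X\subset \P^4$ without a point over a field of cohomological dimension $1$. So the vanishing of Brauer groups over $\Qab$ cannot by itself give the statements above.

Also in 2004, de Jong \cite{dJ04} proved that period equals index on complex surfaces. Lieblich \cite{Li08} related the problem for a curve over a field to rational points on moduli of twisted bundles. Over number fields, Lieblich, Parimala and Suresh \cite{LPS14} derived bounds for the index and the $u$-invariant in this way, assuming Colliot-Th\'el\`ene's conjecture on zero-cycles.

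In 2026, Colliot-Th\'el\`ene and Skorobogatov \cite{CTSk26} used the converse to the Gross--Zagier--Kolyvagin theorem announced by OpenAI \cite{OA26} to treat certain families of surfaces $X\subset\P^4$ of Picard rank one over $\Q$. That converse concerns elliptic curves over $\Q$, and Heegner points are not available over a general number field.

\subsection{Main results}

All the results below are unconditional.

\begin{thm}\label{mainA}
Let $\cK$ be a field of transcendence degree $1$ over $\Qab$.

(i) Every quadratic form in at least $5$ variables over $\cK$ is isotropic. If $\cK$ is finitely generated over $\Qab$, then $u(\cK)=4$.

(ii) Every class in $\Br(\cK)$ whose period is a power of $2$ has index equal to its period.
\end{thm}

\begin{thm}\label{mainB}
Let $k$ be a number field and let $X\subset\P^n_k$ be defined by two quadratic forms. If $n\geq 2r+4$, then $X$ contains a linear space of dimension $r$ defined over $k(\mu_N)$ for some $N$.
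\end{thm}

Both are proved in \S\ref{sec6}. The bound in Theorem \ref{mainB} is the same as over a finite field \cite[\S 2.1]{CT24}, and it is sharp. The two theorems come from a general criterion.

\begin{thm}\label{mainC}
Let $Z$ be a smooth, projective, geometrically rationally connected variety over a number field $k$. Assume:

(a) $Z(k_v^{\rm nr})\neq\emptyset$ for every finite place $v$;

(b) there is a dense open set $Z^\circ\subset Z$ such that, for every algebraic extension $E$ of $k(\mu_\infty)$, any two points of $Z^\circ(E)$ are $R$-equivalent on $Z_E$.

Then $Z$ has a point over an extension of odd degree of $k(\mu_\infty)$.
\end{thm}

This is proved in \S\ref{sec4}. Its arithmetic input is the following statement, in which the essential point is that $d$ is a \emph{rational} number.

\begin{thm}\label{mainD}
Let $F\neq\Q$ be a totally real field and $f$ a binary quartic form over $F$ with discriminant $\Delta\neq0$. Let $E$ be the Jacobian of the curve $y^2=f$. Assume:

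(a) the curve $y^2=f$ has points in every completion of $F$;

(b) the Galois modules $E[2]$ and $E[3]$ are irreducible;

(c) there is a prime $p>3$, totally split in $F$, such that $f$ is integral above $p$ and $N_{F/\Q}(\Delta)$ has $p$-adic valuation $1$.

Then the curve $dy^2=f$ has an $F$-point for some integer $d>0$.
\end{thm}

This is proved in \S\ref{sec3}.

We do not obtain the Hasse principle over the number field itself for $n=4$ or $5$: the twist by $d$ cannot be removed from our argument. Nor does the method apply to Brauer classes of odd period.

\subsection{Plan of the article}

In \S\ref{sec2} we recall results on elliptic curves. We then construct totally real points on curves, following Moret-Bailly \cite{MB89} and Scheiderer \cite{Sch00}, and families of rational curves, following Koll\'ar \cite{Kol03,Kol04}.

In \S\ref{sec3} we first reduce a Selmer group by twisting, by Swinnerton-Dyer's method in the form given in \cite{MR10,HS16}. We must then find a nonzero Heegner point on a further twist which keeps this Selmer group. Reducing a form of weight $3/2$ modulo $2$ to one of integral weight is an idea of Ono and Skinner \cite{OS98}. Trace identities for the resulting Hecke operators are used in \cite{OA26} and by Burungale and Tian \cite{BT26}. We borrow this idea, but use no theorem from those two papers. Heegner points were used by \c{C}iperiani and Wiles \cite{CW08} to find solvable points on curves of genus one over $\Q$.

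In \S\ref{sec4} we join a quadratic point to its conjugate by two conjugate rational curves. We smooth this cycle to a curve of genus one which satisfies the hypotheses of Theorem \ref{mainD}. Applied to a Weil restriction, this gives Theorem \ref{mainC}.

In \S\ref{sec5} we attach to a biquaternion algebra over $k(C)$ a variety as in Theorem \ref{mainC}. It is a variant of the moduli spaces of \cite{Li08,LPS14}. The applications are in \S\ref{sec6}.

\subsection{Notation}

We write $G_F$ for the absolute Galois group of $F$, and ${\rm nr}$ for a maximal unramified extension. If $F$ is a number field, $\A_F$ is its ring of ad\`eles and $\hF$ its ring of finite ad\`eles. If $F$ is totally real, $F_+$ is its group of totally positive elements.

The quadratic twist of an elliptic curve $A$ by $d$ is $A^d$, and we identify $A^d[2]$ with $A[2]$. The $2$-Selmer group is $\Sel(A)\subset H^1(F,A[2])$.

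A field is \emph{fertile} if every smooth curve with a rational point has infinitely many. A morphism $\gamma:\P^1\to Y$ is \emph{very free} if $\gamma^*T_Y$ is ample.

\section{Known results and preparations}\label{sec2}

\subsection{Elliptic curves}

\begin{thm}\label{known}
Let $A$ be an elliptic curve over a totally real field $F$, with multiplicative reduction at some prime.

(a) \cite{FLHS15} If $A[3]$ is absolutely irreducible over $F(\mu_3)$, then $A$ is modular.

(b) \cite{DD11} The root number of $A$ is $(-1)^s$, where $s$ is the corank of its $2^\infty$-Selmer group.

(c) \cite[Thm.~B]{FH95} Suppose $A$ modular. Prescribe the square class of $m\in F^\times$ at a finite set of places containing the real places and the bad primes. The twists $A^m$ then all have the same root number. If it is $1$, one of them has $L(A^m,1)\neq0$. If it is $-1$, one of them has $L'(A^m,1)\neq 0$.

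(d) \cite[Thm.~A]{Zh01} If $A$ is modular and $L(A,1)\neq0$, then $A(F)$ is finite.
\end{thm}

The Gross--Zagier formula and the description of supersingular points will be recalled in \S\ref{heegner}. The next statement is contained in \cite[Lemmas 2.10, 2.11, Prop.~3.3]{MR10}.

\begin{prop}[Mazur--Rubin]\label{MR}
Let $A$ be an elliptic curve over a number field $F$. Suppose that $F(\sqrt d)/F$ is unramified at the primes of type $I_1$, and split at the other bad primes, at the dyadic primes and at the real places. Let $R$ be the set of ramified primes $\fq$ with $A(F_\fq)[2]\neq0$.

(a) If $R=\emptyset$, then $\Sel(A^d)=\Sel(A)$.

(b) Suppose that $R=\{\fq\}$, that $A(F_\fq)[2]\simeq\Z/2$, and that the localisation map $\Sel(A)\to H^1(F_\fq,A[2])$ is nonzero. Then $\Sel(A^d)$ is its kernel.
\end{prop}

\subsection{Totally real points}

The curves in Lemmas \ref{local} and \ref{odd} are smooth, projective and geometrically connected.

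\begin{lemma}\label{local}
Let $C$ be a curve over a real or $p$-adic field $\Phi$. Let $I\subset C(\Phi)$ be open and nonempty, and let $D$ be a divisor of positive degree. For $n$ sufficiently divisible, $|nD|$ contains a sum of distinct points of $I$. If $\Phi=\R$ and $D$ is a point of $I$, this holds for all large $n$.
\end{lemma}

\begin{proof}
We may assume that the genus $g$ is positive. Consider the map $(x_i)\mapsto\sum x_i-gD$ from $I^{g\deg D}$ to the compact group $J(\Phi)$, where $J$ is the Jacobian. It is a submersion on a dense open set, whose image $U$ is open. The sum of $r$ copies of $U$ contains $0$ when $r$ is sufficiently divisible. Among the solutions with $r\geq3$, any two blocks of points can be moved freely, since a third block can compensate. Hence a general solution consists of distinct points.

In the last case, take for $I$ an arc through $D$. Then $U\subset J(\R)^0$, and the sum of $r$ copies of $U$ is all of $J(\R)^0$ for large $r$. One may then add any further points of $I$, and so reach every large degree.
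\end{proof}

\begin{lemma}\label{odd}
Let $B$ be a curve over a totally real field $F$, and $b_0\in B(F)$. Let $S$ be a finite set of places containing the real ones. For every large $n$, there is $s\in H^0(B,\cO(nb_0))$ whose divisor is a closed point $b$ of degree $n$, with $F(b)$ totally real, all of whose conjugates lie in prescribed $v$-adic neighbourhoods of $b_0$ for $v\in S$.

We may also impose nonempty open conditions on $s$ at finitely many other places, and require the fibre at $b$ of finitely many given irreducible finite covers of $B$ to be irreducible.
\end{lemma}

\begin{proof}
At a finite place of $S$, take $s$ close to a section with divisor $nb_0$. At a real place, use Lemma \ref{local}. If $B'\to B$ is an irreducible cover, the variety of pairs $(s,b')$ such that $s$ vanishes at the image of $b'$ is a vector bundle over $B'$, so it is irreducible. Now apply Hilbert's irreducibility theorem with weak approximation \cite{Ek90}.
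\end{proof}

Let $\Q^{\rm tr}$ be the field of totally real numbers and $\Omega_0=\Qab\cap\Q^{\rm tr}$. Let $\Omega$ be the fixed field of a pro-$2$ Sylow subgroup of $\Gal(\Q^{\rm tr}/\Omega_0)$. A finite extension $L$ of $\Omega$ inside $\Q^{\rm tr}$ will be called \emph{special}.

\begin{lemma}\label{special}
Let $L$ be special and $F\subset L$ a number field. Every totally real extension $F'/F$ of odd degree embeds in $L$ over $F$. The field $L$ is fertile.
\end{lemma}

\begin{proof}
The factors of $F'\otimes_FL$ are totally real, so their degrees over $L$ are powers of $2$. The sum of these degrees is odd, so one of them is $1$. Fertility follows by applying Lemma \ref{odd} with $n$ odd.
\end{proof}

\begin{prop}\label{tower}
Let $Y/\Q$ be smooth, projective and geometrically connected, with points in $\R$ and in every $\Q_p^{\rm nr}$. There is a tower $\Omega=L_0\subset\dots\subset L_r$ of special fields such that $Y(L_r)\neq\emptyset$ and $L_{j+1}=L_j(\sqrt{a_j})$, where $a_j$ lies in a number field $F_j\subset L_j$ and $F_j(\sqrt{a_j})/F_j$ is everywhere unramified.
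\end{prop}

\begin{proof}
We first reduce to a curve. Pick a closed point $y$ of $Y$, and let $S_1$ consist of $\infty$ and the primes ramified in $\Q(y)$. Consider complete intersection curves of high degree through $y$. For each $v\in S_1$, some smooth member over $\Q_v$ passes through a real or unramified point. Weak approximation gives a curve $C\subset Y$ satisfying the same hypotheses as $Y$. Let $g$ be its genus and $D$ a divisor of positive degree on $C$.

We claim that, for $n$ sufficiently divisible, $|nD|$ has a reduced totally real member over $\R$ and a reduced unramified member over \emph{every} $\Q_p$. Let $p$ be a prime of good reduction and $n\geq8g+8$. By Riemann--Roch, the sections over $\F_p$ with a double zero at a given closed point of degree $e\leq\frac12\deg(nD)$ have codimension at least $3e/2$. There are at most $(2g+2)p^e$ such points. So if $(2g+2)\sum_{e\geq1}p^{-e/2}<1$, there is a reduced member over $\F_p$, and we lift it.

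The remaining places form a finite set independent of $n$. There we use Lemma \ref{local}, over an unramified extension if necessary. In that case we choose $I$ disjoint from its conjugates, and take the sum of the conjugate divisors. This proves the claim.

Choose a reduced $D_0\in|nD|$ over $\Q$. Then choose a general $D_\infty\in|nD|$ which is totally real, and unramified at the primes where $D_0$ is ramified. Divisors with a triple point have codimension $2$. So the pencil spanned by $D_0$ and $D_\infty$ defines a map $C\to\P^1$ whose fibres have multiplicities at most $2$. The same is true modulo every prime outside a finite set $S_2$ containing $2$.

Take a reduced fibre over some $t\in\P^1(\Q)$, with $t$ close to $\infty$ in $\P^1(\R)$ and, for $p\in S_2$, close to a point of $\{0,\infty\}$ whose fibre is unramified at $p$. The splitting field $K$ of this fibre is totally real and unramified at $S_2$, and its inertia groups have order at most $2$.

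Let $M\subset\Omega_0$ be generated by the square roots of the primes ramified in $K$. By Abhyankar's lemma, $KM/M$ is everywhere unramified. As $\Gal(K\Omega/\Omega)$ is a $2$-group, $K\Omega/\Omega$ is a tower of quadratic extensions $L_{j+1}/L_j$. We take $F_j=L_j\cap KM$.
\end{proof}

\subsection{Rational curves through conjugate points}

Let $Y/\Q$ be smooth, projective, geometrically rationally connected and of positive dimension. We use two theorems of Koll\'ar.

\begin{itemize}
\item Over $\Qb$ there is an irreducible family $V\times\P^1\to Y$ of very free curves, constant on $V\times0$, such that $V\times\infty\to Y$ is dominant with geometrically irreducible generic fibre \cite[Thm.~3]{Kol03}.
\item Over a fertile field, two $R$-equivalent points are the images of $0$ and $\infty$ under a very free morphism \cite[Thm.~23]{Kol04}.
\end{itemize}

\begin{prop}\label{path}
There is a dense open set $Y_1\subset Y$ with the following property. Let $L'/L$ be a quadratic extension of special fields, with conjugation $\sigma$, and let $t_1\neq t_2$ be in $\P^1(L')$. Let $P\in Y_1(L')$ be $R$-equivalent to $\sigma P$. Then there exist $\gamma:\P^1_{L'}\to Y$ with $\gamma(t_1)=P$, $\gamma(t_2)=\sigma P$, and an irreducible open set $W\subset\Mor(\P^1,Y)_{\Qb}$ of very free maps, such that:

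(i) $W$ contains $\gamma$ and $\sigma\gamma$;

(ii) the evaluation $W\to Y\times Y$ at $(t_1,t_2)$ has geometrically irreducible generic fibre.
\end{prop}

\begin{proof}
Consider the stack, over $\Qb$, of stable maps of genus $0$ whose noncontracted components are very free. It is smooth. Call its connected components of positive degree \emph{types}. For a type $\mathsf w$, let $\mathsf w_i$ be the smooth connected stack obtained by adding $i$ marked points. Say that $\mathsf w$ is \emph{good} if $\Qb(Y\times Y)$ is algebraically closed in the function field of $\mathsf w_2$.

Since $\mathsf w_2$ is normal, this algebraic closure embeds in the function field of any irreducible family in $\mathsf w_2$ which dominates $Y\times Y$. Gluing two members of Koll\'ar's family at $0$, we see that good types exist.

Let $\mathsf w$ be good and $\mathsf w'$ arbitrary. Both $\mathsf w_1$ and $\mathsf w'_1$ are smooth over $Y$, and $\mathsf w_1\to Y$ has geometrically irreducible generic fibre. So $\mathsf w_1\times_Y\mathsf w'_1$ is irreducible. Hence all the ways of gluing a member of $\mathsf w$ to a member of $\mathsf w'$ give the same type $\mathsf w*\mathsf w'$.

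This type is good. Indeed, the family $\mathsf w_2\times_Y\mathsf w'_2$ has geometrically irreducible generic fibre over $Y\times\mathsf w'_2$. So the algebraic closure in question comes from a finite cover of the second factor of $Y\times Y$. By symmetry it also comes from the first factor, so it is trivial.

The product of the conjugates of a good type is a good type $\mathsf u$ stable under $G_\Q$. Let $Y_1$ be the image of $\mathsf u_1\to Y$.

Let $\gamma_0$ be a very free curve over $L'$ from $P$ to $\sigma P$. Let $\beta$ be a member of $\mathsf u$ through $P$, defined over an extension of $L'$ of degree $m$. To a line contracted to $P$, attach $\gamma_0$, $\sigma\gamma_0$ and the $m$ conjugates of $\beta$, the last ones at conjugate points. Mark a further rational point of this line, and the point of $\gamma_0$ above $\sigma P$. This stable map is defined over $L'$. Its type is
\[
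\mathsf w=(\mathsf u^{*m}*[\gamma_0])*[\sigma\gamma_0]=(\mathsf u^{*m}*[\sigma\gamma_0])*[\gamma_0],
\]
which is good and stable under $G_L$.

On this tree, the pullback of $T_Y$ twisted down by the two marked points has no $H^1$. So the fibre of $\mathsf w_2$ over $(P,\sigma P)$ is smooth at our $L'$-point, and its general member nearby is irreducible. As $L'$ is fertile, this fibre contains an irreducible curve over $L'$. We parametrise it so that the marked points are $t_1,t_2$, and call it $\gamma$. Take for $W$ the space of very free maps of type $\mathsf w$.
\end{proof}

\section{Curves of genus one over totally real fields}\label{sec3}

We prove Theorem \ref{mainD}. Let $\delta\in H^1(F,E[2])$ be the class of the torsor of roots of $f$. The curve $dy^2=f$ is the $2$-covering of $E^d$ of class $\delta$. By (a), $\delta\in\Sel(E)$. We may assume $\delta\neq0$.

By (c), $E$ has type $I_1$ at one prime $\fp$ above $p$, and good reduction at the others. Inertia at $\fp$ acts by transvections. By (b), the image of $G_F$ on $E[2]$ is therefore $S_3$, and its image on $E[3]$ contains $\SL_2(\F_3)$. So $E$ is modular by Theorem \ref{known}(a).

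Let $\nu=[F:\Q]$ and let $\widetilde F$ be the Galois closure of $F$. Let $\widetilde F_2$ be the Galois closure of $F(E[2])$ over $\Q$. The action on the conjugates of $E[2]$ embeds $\Gal(\widetilde F_2/\widetilde F)$ in $S_3^\nu$. Some inertia element $g_0$ at $p$ maps to $(\tau,1,\dots,1)$, where $\tau$ is a transposition. The conjugates of this element generate $S_3^\nu$, so
\begin{equation}\label{wreath}
\Gal(\widetilde F_2/\widetilde F)=S_3^\nu,\qquad G_{\widetilde F\Qab}\text{ has image containing }A_3^\nu .
\end{equation}

\subsection{Reducing the Selmer group}

\begin{prop}\label{reduce}
There is an integer $d_0>0$, prime to $p$, with $\Sel(E^{d_0})=\{0,\delta\}$.
\end{prop}

\begin{proof}
Suppose that $A=E^{d_0}$, with $d_0>0$ prime to $p$, has two independent Selmer classes $\delta,\epsilon$. It is enough to find a further twist which removes $\epsilon$, keeps $\delta$, and adds nothing.

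The normal subgroup $A_3^\nu$ of $\Gal(\widetilde F_2/F)$ has odd order and no invariants in $E[2]$. So $\delta$ and $\epsilon$ stay independent over $\widetilde F_2$. As $E[2]$ is absolutely irreducible, they define a surjection $G_{\widetilde F_2}\to E[2]^2$. It remains surjective on $G_{\widetilde F_2\Qab}$, because $G_F$ acts trivially on $\Gal(\widetilde F_2\Qab/\widetilde F_2)$.

Using \eqref{wreath}, we can therefore multiply $g_0$ by an element of $G_{\widetilde F\Qab}$ to get an element $g$ such that:
\begin{itemize}
\item its first component in $S_3^\nu$ is $\tau$, and the others are $3$-cycles;
\item $\delta(g)\in(\tau-1)E[2]$ and $\epsilon(g)\notin(\tau-1)E[2]$.
\end{itemize}
Moreover $g$ fixes the roots of unity of order prime to $p$.

By Chebotarev's theorem, there is a large prime $q$ whose Frobenius agrees with $g$ on any given number field. Such a $q$ is a square at the dyadic primes and at the bad primes of $A$ other than $\fp$. Proposition \ref{MR}(b) applies, and gives $\delta\in\Sel(A^q)\subsetneq\Sel(A)$.
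\end{proof}

From now on $A=E^{d_0}$. Its $2^\infty$-Selmer corank is $1$, since $A(F)[2]=0$ and the Cassels pairing is alternating. Its root number is $-1$ by Theorem \ref{known}(b).

Call a rational prime \emph{silent} if it splits in $\widetilde F$, is unramified in $\widetilde F_2$, and all the components of its Frobenius in $S_3^\nu$ are $3$-cycles. We look for a product $d$ of silent primes such that $A^d(F)$ is infinite.

\subsection{Heegner points and ternary forms}\label{heegner}

An unramified twist at $\fp$ changes the local root number. So Theorem \ref{known}(c) gives a totally negative $m\in F$, a unit at $\fp$, with $L(A^m,1)\neq0$. The group $A^m(F)$ is finite by Theorem \ref{known}(d).

Let $M_0$ be a positive multiple of $8\,{\rm disc}(F)$, and let $\Sigma_0$ be the set of primes of $F$ dividing $M_0$. We choose $M_0$ so that $\Sigma_0$ generates the class group and so that, outside $\Sigma_0$, the curve $A$ has good reduction and $m$ is a unit.

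By Theorem \ref{known}(c) again, there is $n_1\in F_+$, a square at $\Sigma_0$, with $L'(A^{n_1},1)\neq0$. Put $N_1=-mn_1$, and $K_N=F(\sqrt{-N})$ for $N\in F_+$. The $L$-function of $A^m$ over $K_{N_1}$ has a simple zero at $1$.

We apply the Gross--Zagier formula of Yuan, Zhang and Zhang \cite[Thm.~1.2]{YZZ13} with the trivial character. The local root numbers determine a quaternion algebra $B$ over $F$ containing $K_{N_1}$. It is split at exactly one real place, and at all primes outside $\Sigma_0$. Let $G$ be its adjoint group. For $U\subset G(\hF)$ compact and open, let $X_U/F$ be the Shimura curve with complex points
\[
G(F)\backslash(\C\setminus\R)\times G(\hF)/U .
\]
It is projective, as $F\neq\Q$. Let $V\subset B$ be the space of elements of trace zero. An element $x\in V$ of norm $N\in F_+$ embeds $K_N$ in $B$, and fixes a point $h_x$ of $\C\setminus\R$. The CM points $[h_x,g]$ are defined over $K_N^{\rm ab}$. The group $\Gal(K_N^{\rm ab}/K_N)$ acts on them through left multiplication of $g$ by id\`eles of $K_N$.

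The formula yields an $F$-morphism $\varphi:X_U\to A^m$, and a CM point for $K_{N_1}$, such that the sum of $\varphi$ over the Galois orbit of this point has infinite order. We may take $U=\prod U_v$ maximal outside $\Sigma_0$. Indeed, an unramified representation is spanned by the translates of its spherical vector, and translating $\varphi$ amounts to changing the CM point. We also take one $U_v$ torsion-free.

After multiplying $\varphi$ by a nonzero integer, we have $\varphi\circ T_\fq=a_\fq\varphi$ for all $\fq\notin\Sigma_0$, where $a_\fq$ is the trace of Frobenius of $A^m$.

For $v\notin\Sigma_0$, let $\Phi_v$ be the characteristic function of the lattice of integral matrices in $V_v$. Suppose given, for each $v\in\Sigma_0$, a $U_v$-invariant Schwartz function $\Phi_v:V_v\to\Z$. Put $\Phi=\prod\Phi_v$. For $z\in\hF^\times$ and $x\in V$ of norm $N\in F_+$, define
\[
y(N,z)=\sum_{g\in K_N^\times\backslash G(\hF)/U}\Phi(z\,g^{-1}xg)\,\varphi([h_x,g]).
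\]
The sum is finite. Its coefficients are constant on Galois orbits, so $y(N,z)\in A^m(K_N)$.

\begin{lemma}\label{Phi}
One can choose the $\Phi_v$ for $v\in\Sigma_0$, each even or odd and supported on vectors of norm in $N_1F_v^{\times2}$, and $z_1\in\hF^\times$, so that $y_1=y(N_1,z_1)$ has infinite order.
\end{lemma}

\begin{proof}
The Galois orbit of $[h_x,g_1]$ is cut out by the condition that $g^{-1}xg$ lie in the $U$-orbit of $g_1^{-1}xg_1$.

For $v\in\Sigma_0$, the local orbit is compact and open among the vectors of norm $N_1$. Its characteristic function extends to an invariant Schwartz function with the required support. Twice this function is the sum of an even and an odd function with integer values.

For $v\notin\Sigma_0$, primitive integral matrices of trace zero and given norm are all conjugate to a companion matrix under $\GL_2(\cO_v)$. So on vectors of norm $N_1$, the characteristic function of the orbit is $\Phi_v(\varpi^{-j}\cdot)-\Phi_v(\varpi^{-j-1}\cdot)$ for some $j$. It is simply $\Phi_v$ for almost all $v$.

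Expanding the product, we write a nonzero multiple of the orbit sum as a combination of points of the form $y(N_1,z)$. One of them has infinite order.
\end{proof}

Let a bar denote conjugation in $K_N/F$. As $A^m(F)$ is finite, $w=y_1-\overline{y_1}$ has infinite order. We regard $w$ as a point of $A^{n_1}(F)$.

\begin{lemma}
There are infinitely many primes $\fl$ of degree one, inert in $K_{N_1}$, at which the reduction of $w$ has even order.
\end{lemma}

\begin{proof}
Put $M_j=A^{n_1}[2^j]$ and $K=K_{N_1}$. By Serre's open image theorem, the image of $G_K$ on the $2$-adic Tate module contains a nontrivial homothety. So $H^1(\Gal(K(M_j)/F),M_j)$ has exponent bounded independently of $j$. For large $j$, the Kummer cocycle $\kappa$ of $w$ is then nonzero on $G_{K(M_j)}$. Its image on that group is a submodule of $M_j$, so it contains $M_1\simeq(\Z/2)^2$.

If $c$ is a complex conjugation, the group $(c-1)M_j$ is cyclic. Hence $\kappa(hc)\notin(c-1)M_j$ for some $h\in G_{K(M_j)}$. At a prime with Frobenius $hc$, the reduction of $w$ is not divisible by $2^j$, so its order is even.
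\end{proof}

Fix such a prime $\fl$, of large residue characteristic $\ell$, and put $\Sigma=\Sigma_0\cup\{\fl\}$. Let $B'$ be the totally definite quaternion algebra which is ramified at $\fl$ and agrees with $B$ at the other finite places. Define $G'$ and $V'$ accordingly, and identify them with $G$ and $V$ away from $\fl$. Let $U'$ agree with $U$ away from $\fl$, and let $U'_\fl$ be the image of the units of the maximal order. Thus $G'(F_\fl)/U'_\fl=\Z/2$.

Fix a place of $\Qb$ above $\fl$. We recall the following from \cite[\S 11]{Car86} and \cite[\S 3]{CV05}.
\begin{itemize}
\item CM points for a field in which $\fl$ is inert have supersingular reduction.
\item The supersingular points are identified with $G'(F)\backslash G'(\hF)/U'$, compatibly with change of level and Hecke action away from $\fl$.
\item Frobenius acts on them by the nontrivial element of $G'(F_\fl)/U'_\fl$.
\end{itemize}
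Reduce $\varphi$ at these points and take $2$-primary parts. This gives a function $\psi$ on $G'(F)\backslash G'(\hF)/U'$, with values in a finite abelian $2$-group $\mathcal A$, such that $T_\fq\psi=a_\fq\psi$ for $\fq\notin\Sigma$.

Choose an odd function, with values $\pm1$, on the nonzero elements of trace zero of the residue field $\F_{\ell^2}$ of $B'_\fl$. Pull it back to the units in $V'_\fl$, and extend it by zero to get $\Phi'_\fl$. Put $\Phi'=\Phi'_\fl\prod_{v\neq\fl}\Phi_v$.

The group $G'(F)$ acts freely on $G'(\hF)/U'$. Let $g_i$ run through representatives of the orbits, and put
\begin{equation}\label{cdef}
c(N,z)=\sum_i\ \sum_{x\in V',\ \Nrd x=N}\Phi'(z\,g_i^{-1}xg_i)\,\psi(g_i)\ \in\mathcal A .
\end{equation}
This is zero unless $N\in F_+$, $N/N_1$ is a square at $\Sigma$, and $Nz^2$ is integral outside $\Sigma$.

\begin{prop}\label{cprop}
(i) We have $c(N_1,z_1)\neq0$.

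(ii) If $d\in F_+$ is a unit at $\fl$ and $c(-md,z)\neq0$ for some $z$, then $A^d(F)$ is infinite.

(iii) Let $\fq\notin\Sigma$, with uniformiser $\varpi$. If $Nz^2$ is integral at $\fq$, then
\[
a_\fq\,c(N,z)=c(N,z\varpi)+\Bigl(\frac{-Nz^2}{\fq}\Bigr)c(N,z)+{\rm N}\fq\cdot c(N,z/\varpi).
\]
\end{prop}

\begin{proof}
Let $N\in F_+$, with $N/N_1$ a square at $\Sigma$, and with $N$ and $z$ units at $\fl$. This covers both (i) and (ii). There is $x\in V$ of norm $N$. We claim that $c(N,z)$ is, up to sign, the $2$-primary part of the reduction of $y(N,z)-\overline{y(N,z)}$.

Since $\fl$ is inert in $K_N$, only one coset $g_\fl U_\fl$ contributes to $y(N,z)$, and it is fixed by $K_N^\times$. At infinite level away from $\fl$, let $(e,g_0)$ represent the reduction of $[h_x,g_\fl]$, where $e\in\Z/2$ and $g_0$ is prime to $\fl$. For $g$ prime to $\fl$, the point $[h_x,g_\fl g]$ then reduces to $(e,g_0g)$.

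The prime-to-$\fl$ part of $1+x$ fixes $[h_x,g_\fl]$. So $g_0(1+x)g_0^{-1}$ is the product of an element of $B'^\times$ and a central id\`ele. Taking traces shows that this id\`ele lies in $F^\times$. Thus $x'=g_0xg_0^{-1}$ is an element of $V'$ of norm $N$.

All such elements are conjugate under $G'(F)$, so \eqref{cdef} unfolds to
\[
c(N,z)=\sum_{g\in K_N^\times\backslash G'(\hF)/U'}\Phi'(z\,g^{-1}x'g)\,\psi(g).
\]
The terms with component $e$ at $\fl$ give the reduction of $y(N,z)$, up to sign. The other terms give its Frobenius conjugate with the opposite sign. Indeed, a uniformiser of $B'_\fl$ acts by $-1$ on residues of trace zero, and $\Phi'_\fl$ is odd. This proves the claim, and (i) follows.

In (ii), the point $y(N,z)-\overline{y(N,z)}$ belongs to $A^d(F)$, and its reduction has even order. As $A^d(F)[2]=0$, it has infinite order.

For (iii), move $T_\fq$ from $\psi$ to $\Phi_\fq$. We must count the neighbours of $M_2(\cO_\fq)$ in the tree of maximal orders which contain a given $x\in V_\fq$ of integral norm. There are ${\rm N}\fq+1$ of them if $x/\varpi$ is integral, $1+\bigl(\frac{-\Nrd x}{\fq}\bigr)$ if $x$ is primitive, one if $\varpi x$ is primitive, and none otherwise. This is the stated formula.
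\end{proof}

\subsection{A Galois representation in characteristic $2$}

Choose a homomorphism $\mathcal A\to\Z/2^k$ which sends the subgroup generated by all the $c(N,z)$ onto the subgroup of order $2$. Lift the resulting values of $\psi$ to integers. The corresponding sums \eqref{cdef} are all divisible by $2^{k-1}$. Let $\tilde c(N,z)\in\Z$ be their quotients by $2^{k-1}$. If $\tilde c(N,z)$ is odd, then $c(N,z)\neq0$.

Let $\cO^{\Sigma}=\prod_{v\notin\Sigma}\cO_v^\times$. Define $\bar c:\hF^\times\to\F_2$ by
\[
\bar c(Nz^2u)=\tilde c(N,z)\bmod 2\qquad(N\in F_+,\ z\in\hF^\times,\ u\in\cO^{\Sigma}),
\]
and by $\bar c=0$ on the other id\`eles. To see that this makes sense, note that
\begin{equation}\label{squares}
F_+\cap\hF^{\times2}\cO^{\Sigma}=F^{\times2},
\end{equation}
since $F$ has no unramified quadratic extension split at $\Sigma$. So $(N,z)$ is determined up to the substitutions $(Nt^2,z/t)$ with $t\in F^\times$, and up to multiplication of $z$ by $\cO^\Sigma$ and by local signs. These change $\tilde c$ at most by a sign. By construction $\bar c\neq0$.

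For $\fq\notin\Sigma$, define an operator on functions $a:\hF^\times\to\F_2$ by
\[
(T_\fq a)(y)=a(y\varpi)+a(y/\varpi)\ \text{ if $y$ is integral at $\fq$},\qquad (T_\fq a)(y)=0\ \text{ otherwise}.
\]
These operators commute. Let $\T$ be the $\F_2$-algebra they generate, acting on the module generated by $\bar c$.

\begin{prop}\label{galois}
The algebra $\T$ is finite and local with residue field $\F_2$, and every element of its maximal ideal $\fm$ has square zero. There is a continuous $\rho:G_F\to\SL_2(\T)$ lifting $A[2]$ and unramified outside $\Sigma$, with $\tr\rho({\rm Frob}_\fq)=T_\fq$ for all $\fq\notin\Sigma$.
\end{prop}

\begin{proof}
For $y$ integral at $\fq$, we have $T_\fq^2\bar c(y)=\bar c(y\varpi^2)+e\,\bar c(y)+\bar c(y/\varpi^2)$, where $e=1$ if $y$ is a unit at $\fq$ and $e=0$ otherwise. Proposition \ref{cprop}(iii) therefore gives
\[
(T_\fq-a_\fq)^2=0\quad\text{in }\T .
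\]
So $\T$ is local and $\fm$ has the stated property. Note that $a_\fq$ modulo $2$ is the trace of Frobenius on $A[2]$.

We now show that $\bar c$ is the reduction of a Hilbert modular form of weight $2$. Multiply the ternary theta series by the unary one. In other words, use the quadratic space $B'=V'\oplus F$ and the function $\Phi'\otimes 1_{\widehat\cO_F}$. This gives an automorphic form $\theta$ on $\SL_2(\A_F)$, holomorphic of parallel weight $2$ and unramified outside $\Sigma$. Its Fourier coefficients at ${\rm diag}(z,z^{-1})$ are $|z|^2r(N,z)$, where
\[
r(N,z)=\sum_{t\in F,\ zt\in\widehat\cO_F}\tilde c(N-t^2,z)\equiv\tilde c(N,z)\pmod 2 .
\]
The congruence comes from pairing $t$ with $-t$. The centre $\mu_2(\A_F)$ acts on $\theta$ through the character $\varepsilon$ given by the parities of the $\Phi'_v$. This character is trivial outside $\Sigma$ and on $\mu_2(F)$.

Let $R_0$ be any finite set of primes outside $\Sigma$. As $F$ is totally real, the identity component of its id\`ele class group is torsion-free, so $\mu_2(\A_F)/\mu_2(F)$ embeds in $G_F^{\rm ab}$. So does $\prod_{v\in R_0}\cO_v^\times$ (see \cite[Ch.~IX, X]{AT68}). Hence $\varepsilon$ extends to a Hecke character $\omega$ of $2$-power order which is unramified at $R_0$. Let $R$ be the set of primes outside $\Sigma$ at which $\omega$ ramifies. Put
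\[
\Theta(\gamma zh\kappa)=\omega(z)\theta(h)
\]
for $\gamma\in\GL_2(F)$, $z\in\A_F^\times$, $h\in\SL_2(\A_F)$ and $\kappa\in\prod_{v\notin\Sigma\cup R}\GL_2(\cO_v)$.

This is well defined. By \eqref{squares}, in two such decompositions the elements $\gamma$ differ by a scalar and an element of $\SL_2(F)$. Once the scalar is absorbed, the two id\`eles $z$ differ by signs at $\Sigma\cup R$ and at infinity, and by units elsewhere.

Extend $\Theta$ by zero to $\GL_2(\A_F)$. It is a Hilbert modular form of parallel weight $2$ and central character $\omega$. Normalise its coefficients as $a(y)=|y|^{-1}W({\rm diag}(y,1))$, where $W$ is the finite Whittaker function. Then $a(Nz^2u)=\omega(z)r(N,z)$ for $u\in\cO^{\Sigma\cup R}$, and $a$ vanishes elsewhere.

Now sum the right translates of $\Theta$ by ${\rm diag}(u,1)$, where $u\in\prod_{v\in R}\cO_v^\times$ runs through representatives of $F_+\hF^{\times2}\cO^{\Sigma}/F_+\hF^{\times2}\cO^{\Sigma\cup R}$. We obtain a form whose coefficients lie in $\Z_2[\omega]$ and reduce to $\bar c$. For $\fq\notin\Sigma\cup R$, the Hecke operator acts on coefficients by $a(y\varpi)+\omega(\varpi){\rm N}\fq\,a(y/\varpi)$, which reduces to $T_\fq$.

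The Hecke algebra of these forms is finite and reduced over $\Z_2[\omega]$. The Galois representations of the eigenforms (\cite{Tay89} for cusp forms) give it a continuous two-dimensional determinant, unramified outside $\Sigma\cup R$. We push this determinant to $\T$. It is residually absolutely irreducible, so it comes from a representation $\rho$ \cite[Thm.~2.22]{Ch14}. We have $\det\rho=1$, since $\omega(\varpi){\rm N}\fq$ reduces to $1$.

By Chebotarev's theorem, the conjugacy class of $\rho$ does not depend on $\omega$. Since $R_0$ was arbitrary, $\rho$ is unramified with trace $T_\fq$ at every $\fq\notin\Sigma$. Finally $\T$ is generated by the traces of the finite group $\rho(G_F)$, so it is finite.
\end{proof}

\subsection{End of the proof of Theorem \ref{mainD}}

Let $\Gamma=\rho(G_F)$. It is an extension of $S_3$ by a $2$-group. Call an element of $\Gamma$ \emph{even}, \emph{odd} or \emph{silent} if its image in $S_3$ is even, odd or a $3$-cycle. Fix $\zeta\in\Gamma$ of order $3$. Then $1+\zeta+\zeta^2=0$ and $\tr\zeta=1$. Let $\Gamma^0$ be the subgroup generated by the conjugates of $\zeta$, and put $Q=\Gamma/\Gamma^0$.

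\begin{lemma}\label{group}
(i) The group $Q$ is killed by $2$. Every even element of $\Gamma$ is congruent modulo $\Gamma^0$ to a scalar matrix in $\Gamma$.

(ii) The conjugates of $\rho$ define a map $G_{\widetilde F}\to\Gamma^\nu$, under which the image of $G_{\widetilde F\Qab}$ contains $(\Gamma^0)^\nu$.
\end{lemma}

\begin{proof}
(i) By the Frattini argument, the normaliser of $\langle\zeta\rangle$ maps onto $Q$.

An even element of this normaliser commutes with $\zeta$. Up to a power of $\zeta$, it is then $1+\alpha+\beta\zeta$ with $\alpha,\beta\in\fm$. Its determinant is $1+(1+\alpha)\beta$, so $\beta=0$. It is thus a scalar, and its square is $1$.

If $t$ is an odd element of the normaliser, then $t$, $t\zeta$ and $t\zeta^2$ are conjugate and have sum zero. So $\tr t=0$ and $t^2=1$.

(ii) By \eqref{wreath}, some element of $G_{\widetilde F\Qab}$ has its first component silent and the others trivial in $S_3$. Raise it to a large power of $2$. The first component becomes an element of order $3$, and the others become $1$. Conjugating by $G_F$ and using Sylow's theorem, we get $\Gamma^0\times1\times\dots\times1$. The other factors are treated in the same way.
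\end{proof}

Let $\mathcal D$ be the set of products $d$ of distinct silent primes, each congruent to $1$ modulo $M_0$ and different from $\ell$, such that $d/n_1$ is a square at $\fl$. The prime $\ell$ is unramified in $\widetilde F_2(\mu_{M_0})$, and $\fl$ has degree one. So by \eqref{wreath} and Chebotarev's theorem, $\mathcal D$ has elements with arbitrarily many prime factors. For $d\in\mathcal D$, Proposition \ref{MR}(a) gives
\begin{equation}\label{sel}
\Sel(A^d)=\{0,\delta\}.
\end{equation}

Choose $y=Nz^2$ with $\bar c(y)=1$. Let $y_\Sigma$ be its component at $\Sigma$, and $\mathfrak a$ the integral ideal it defines outside $\Sigma$. Consider the linear form
\[
\lambda:\T\to\F_2,\qquad\lambda(t)=(t\bar c)(y_\Sigma).
\]
Then $1=\bar c(y)=\lambda(T_{\mathfrak a})$, where $T_{\mathfrak a}$ is multiplicative in $\mathfrak a$ and $T_{\fq^{j+1}}=T_\fq T_{\fq^j}+T_{\fq^{j-1}}$.

Let $\xi\in Q$ be the Artin symbol of $\mathfrak a$. For $d\in\mathcal D$, the number $N/(-md)$ is totally positive and is a square at $\Sigma$. By reciprocity, $\xi$ is also the Artin symbol of $d\cO_F$. In particular $\xi$ is even.

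The operator $T_{\mathfrak a}$ is a sum of products $\tr g_1\cdots\tr g_r$, with $g_i\in\Gamma$ and $g_1\cdots g_r$ mapping to $\xi$. Each product has an even number of odd $g_i$. We remove them in pairs, and then remove the even elements which are not silent, by means of the identities
\[
\tr g\cdot\tr h=\tr(gh)+\tr(gh^{-1}),\qquad\tr g=\tr(g\zeta)+\tr(g\zeta^2).
\]
Neither operation changes the class in $Q$. So there are \emph{silent} elements $g_1,\dots,g_r$, whose product maps to $\xi$, with
\[
\lambda(\tr g_1\cdots\tr g_r)=1.
\]

Take $d'\in\mathcal D$ with $s>r$ prime ideal factors. Let $h_1,\dots,h_s\in\Gamma$ be their Frobenius elements. Put $g_j=\zeta$ for $r<j\leq s$. By Lemma \ref{group}(i), there are scalars $u_j\in\Gamma$ with $h_j\equiv u_jg_j$ modulo $\Gamma^0$. Both $\prod h_j$ and $\prod g_j$ map to $\xi$, so $\prod u_j\in\Gamma^0$. Changing $u_s$, we may assume $\prod u_j=1$.

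By Lemma \ref{group}(ii) and Chebotarev's theorem, we can replace each prime factor of $d'$ by another rational prime, split in $\widetilde F$ and in the same class modulo $M_0\ell$, so that the Frobenius elements become the $u_jg_j$. This gives $d\in\mathcal D$ with
\[
\lambda\Bigl(\prod_{\fq\mid d}T_\fq\Bigr)=\lambda(\tr g_1\cdots\tr g_r)=1 .
\]

The left-hand side is the value of $\bar c$ at $y_\Sigma\prod_{\fq\mid d}\varpi_\fq$. So this id\`ele has the form $N'z'^2u$ with $c(N',z')\neq0$. Then $N'/(-md)$ is totally positive, is a square at $\Sigma$, and has even valuation elsewhere. By \eqref{squares} we may take $N'=-md$.

Proposition \ref{cprop}(ii) now shows that $A^d(F)$ is infinite. By \eqref{sel}, $\delta$ is the Kummer class of a point of $A^d(F)$. Hence $d_0dy^2=f$ has an $F$-point. \qed

\section{Descent along quadratic extensions}\label{sec4}

Let $Y$ and $Y_1$ be as in Proposition \ref{path}. Let $L\subset L'=L(\sqrt a)$ be a quadratic extension of special fields, and let $P\in Y_1(L')$ be $R$-equivalent to $\sigma P$.

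Identify $\A^5$ with the space of binary quartics $f(x,z)$. The curves $T_f:y^2=f$ in $\P(1,1,2)$ form a flat projective family over $\A^5$. Put
\[
f_0=a(x^2-az^2)^2 .
\]

\begin{prop}\label{family}
There is a smooth, surjective, quasi-projective $L$-morphism $H\to\A^5$, $h\mapsto f_h$, with geometrically irreducible generic fibre, which carries a family of morphisms $T_{f_h}\to Y$. The variety $H$ has an $L$-point $h_0$ above $f_0$.
\end{prop}

\begin{proof}
The curve $T_{f_0}$ has two components, $y=\pm\sqrt a(x^2-az^2)$. Each is identified with $\P^1$ by $\pi=(x:z)$, and they meet above $t_1=\sqrt a$ and $t_2=-\sqrt a$. Take $\gamma$ and $W$ from Proposition \ref{path}. The maps $\gamma$ and $\sigma\gamma$ agree at $t_1$ and at $t_2$. Putting $\gamma$ on one component and $\sigma\gamma$ on the other, we get a morphism $h_0:T_{f_0}\to Y$ defined over $L$. As both are very free, $H^1(T_{f_0},h_0^*T_Y)=0$.

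In the relative scheme of morphisms from the $T_f$ to $Y$, the locus where this $H^1$ vanishes is open, and smooth over $\A^5$. Let $H$ be its connected component through $h_0$. It is geometrically connected.

Over $\Qb$, the variety $W\times_{Y\times Y}W$ parametrises morphisms from $T_{f_0}$ which lie in this locus. It is irreducible, because $W\to Y\times Y$ is smooth with geometrically irreducible generic fibre. It contains $(\gamma,\sigma\gamma)=h_0$ and $(\gamma,\gamma)=\gamma\circ\pi$.

Now $\gamma\circ\pi$ makes sense on every $T_f$. Its $H^1$ vanishes, since $\pi_*\cO_{T_f}=\cO\oplus\cO(-2)$. So $f\mapsto\gamma\circ\pi$ is a section of $H_{\Qb}\to\A^5_{\Qb}$. This gives surjectivity. It also gives the irreducibility, since a smooth connected variety with a rational point is geometrically irreducible.
\end{proof}

\begin{prop}\label{descent}
Assume moreover that $a$ lies in a number field $F\subset L$ with $F(\sqrt a)/F$ everywhere unramified. Then $Y(L)\neq\emptyset$.
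\end{prop}

\begin{proof}
We may enlarge $F$ inside $L$. So assume that $H$ and $h_0$ are defined over $F$. We move $h_0$ twice.

\emph{Step 1: a smooth curve with local points.} Choose a separable quartic $g$ over $F$. As $H\to\A^5$ is smooth, there are a curve $B$, a point $b_0\in B(F)$, a nonconstant function $\lambda$ vanishing at $b_0$, and a rational map $B\dashrightarrow H$ lying above $f_0+\lambda^2g$.

Let $S$ consist of the real and dyadic places, and of the primes at which $f_0$ and $g$ are not integral with independent reductions. Apply Lemma \ref{odd} with $n$ odd and large. We get a point $h_1\in H(F(b))$ above a separable quartic $f_1=f_0+\lambda(b)^2g$.

Above $S$, the value $f_1(1,0)$ is close to $a$, which is a square in $\R$ and in each $F_v^{\rm nr}$. Outside $S$, the form $f_1$ has nonzero reduction after scaling by a square. So $T_{f_1}$ has points at all real places, and over the maximal unramified extension of each finite completion. It has points in almost all completions.

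There are real abelian fields whose residue degrees at finitely many given primes are divisible by a given integer. Using Lemma \ref{special}, we enlarge $F$ inside $L$ by $F(b)$ and by such a field. Then $h_1\in H(F)$, and $T_{f_1}$ has points in every completion of $F$.

\emph{Step 2: the hypotheses of Theorem \ref{mainD}.} Choose a new, general quartic $g$. The squares of quadratic forms have codimension $2$ in $\A^5_{\Qb}$, so the pencil spanned by $f_1$ and $g$ contains none.

The Jacobians of the curves $y^2=f_1+\lambda^2g$ form a rational elliptic surface with $12$ fibres of type $I_1$. Its geometric monodromy on the $2$-torsion and on the $3$-torsion is generated by transvections. It fixes no nonzero vector, because a rational elliptic surface with irreducible fibres has no torsion section. So it is all of $\SL_2(\F_2)$ and $\SL_2(\F_3)$ respectively. The two covers of the $\lambda$-line given by the nonzero torsion points are therefore geometrically irreducible.

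Let $H_g$ be the pullback of $H$ to the affine $\lambda$-line. It is smooth and surjective over this line. Since $g$ is general, its generic fibre is geometrically irreducible. So the two covers remain geometrically irreducible over $H_g$.

Cut $H_g$ by general hypersurfaces of high degree through $b_0=(h_1,0)$. By Bertini's theorem, we obtain a smooth curve through $b_0$ over which both covers are geometrically irreducible. It meets the fibre of $H_g$ over a root of the discriminant transversally, at some point $c$. Let $B$ be its smooth completion. The function $\Delta={\rm disc}(f_1+\lambda^2g)$ on $B$ has a simple zero at $c$.

Outside a finite set $S$ of places, the residue field is large and of odd characteristic, and no member of the reduced pencil is zero or a geometric square. At such a place, every member of our family has geometrically integral reduction after scaling by a square. So it has a local point, over any finite extension. At the places of $S$, in which we include the real ones, every member with $\lambda$ close to $0$ has a local point, as $T_{f_1}$ does.

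Apply Lemma \ref{odd} to $B$, $b_0$, $S$ and the two covers, with $n$ odd and large. The quartic $f=f_1+\lambda(b)^2g$ over $F(b)$ satisfies hypotheses (a) and (b) of Theorem \ref{mainD}.

To obtain (c), we add conditions at one more rational prime. Choose sections $s_1,s_1',s_2$ of $\cO(nb_0)$ over $\Qb$ as follows. The zeros of $s_1$ and of $s_2$ are simple and avoid the zeros and poles of $\Delta$, except that $s_1$ vanishes at $c$. The section $s_1'$ does not vanish at $c$.

Take a large prime $p$, totally split in a Galois number field over which all these data and their zeros are defined. Require $s$ to be close to $s_1+ps_1'$ at one place of $F$ above $p$, and close to $s_2$ at the others. By Hensel's lemma, $p$ splits totally in $F(b)$. Moreover $\lambda(b)$ is integral above $p$, and $\Delta(b)$ has valuation $1$ at one prime above $p$ and $0$ at the others. This is (c).

\emph{Step 3.} By Theorem \ref{mainD}, $T_f$ has a point over $F(b)(\sqrt d)$ for some integer $d>0$. This field embeds in $L$, by Lemma \ref{special} and because $\sqrt d\in\Omega_0$. Since $T_f$ maps to $Y$, we get $Y(L)\neq\emptyset$.
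\end{proof}

\begin{proof}[Proof of Theorem \ref{mainC}]
We may assume $\dim Z>0$ and $\sqrt{-1}\in k$, so that $k\Omega_0=k(\mu_\infty)$. Let $Y=R_{k/\Q}Z$ and $Y^\circ=R_{k/\Q}Z^\circ$. The variety $Y$ is smooth, projective and geometrically rationally connected. It has real points because $k$ is totally imaginary. It has points in every $\Q_p^{\rm nr}$ by (a).

If $L$ is special, every factor of $k\otimes_\Q L$ contains all the roots of unity. By (b), any two points of $Y^\circ(L)$ are $R$-equivalent.

Take the tower of Proposition \ref{tower}, and suppose $Y(L_{j+1})\neq\emptyset$. Since $L_{j+1}$ is fertile, $Y^\circ\cap Y_1$ has an $L_{j+1}$-point. This point is $R$-equivalent to its conjugate, so $Y(L_j)\neq\emptyset$ by Proposition \ref{descent}. By descending induction, $Y(\Omega)\neq\emptyset$.

Thus $Z(k\otimes_\Q\Omega_1)\neq\emptyset$ for some extension $\Omega_1/\Omega_0$ of finite odd degree. Some factor of $k(\mu_\infty)\otimes_{\Omega_0}\Omega_1$ has odd degree over $k(\mu_\infty)$, and $Z$ has a point in it.
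\end{proof}

\section{Biquaternion algebras on a curve}\label{sec5}

Let $C$ be a smooth, projective, geometrically connected curve over a number field $k$. Let $\mathcal B$ be a tensor product of two quaternion algebras over $k(C)$. The product $\iota$ of the two canonical involutions is an orthogonal involution. Fix a maximal $\cO_C$-order $\Lambda$ in $\mathcal B$, and a very ample line bundle $\cL$ on $C$. A subscript $E$ denotes extension of constants to a field $E\supset k$.

\subsection{Half-modules}

The order $\Lambda_E$ is hereditary. At a geometric point of $C$, it is a full matrix algebra if $\mathcal B$ is unramified at the corresponding point, and it has two blocks of size $2$ otherwise.

Suppose that ${\rm cd}(E)\leq1$. Let $x$ be a closed point of $C_E$, with complete local ring $\cO_x$ and fraction field $\cK_x$. The finite extensions of the residue field have trivial Brauer group. So the completion of $\Lambda_E$ at $x$ is $M_2(\Lambda'_x)$, where $\Lambda'_x$ is one of the following orders in a quaternion algebra $Q_x$:
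\begin{itemize}
\item $M_2(\cO_x)$;
\item the Iwahori order in $M_2(\cK_x)$;
\item the maximal order of a ramified division algebra.
\end{itemize}
In each case, as norms between finite extensions of $E$ are surjective,
\begin{equation}\label{norms}
\Nrd(\Lambda_x'^\times)=\cO_x^\times,\qquad\Nrd(Q_x^\times)=\cK_x^\times .
\end{equation}

For any field $E$, a \emph{half-module} is a coherent right $\Lambda_E$-module $\cE$ such that $\cE\oplus\cE$ is locally isomorphic to $\Lambda_E$. If one exists, then $\mathcal B_E$ has index at most $2$. By the Krull--Schmidt theorem, any two half-modules have isomorphic completions at each point. Half-modules are locally projective. So being a half-module is an open condition in flat families, and a family of them over $S$ is \'etale locally constant on $C\times S$.

The generic fibre $M$ of a half-module has reduced dimension $2$. Consider the alternating $E(C)$-bilinear forms $\beta$ on $M$ with $\beta(vb,v')=\beta(v,v'\iota(b))$ for $b\in\mathcal B_E$. Splitting $\mathcal B_E$, one sees that they form a line. Let $D(M)$ be the dual line, with its universal form $\beta:M\times M\to D(M)$. An automorphism $g$ of $M$ acts on $D(M)$ by $\Nrd(g)$.

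Let $D(\cE)\subset D(M)$ be the line bundle generated by $\beta(\cE,\cE)$. Since families are \'etale locally constant, this construction applies to families and commutes with base change. For a line bundle $\mathcal N$ we have $D(\cE\otimes\mathcal N)=D(\cE)\otimes\mathcal N^{2}$.

Let $Z_m$ be the locally closed subscheme of the Quot scheme which parametrises quotients $\Lambda\to\cE$ such that:
\begin{itemize}
\item $\cE$ is a half-module;
\item $H^1(\cE)=0$, and $\cE$ is globally generated as an $\cO$-module;
\item the class of $D(\cE)$ in ${\rm Pic}_{C/k}$ is $\cL^{2m}$.
\end{itemize}
A point of $Z_m$ is thus a half-module together with a section which generates it over $\Lambda$.

The scheme $Z_m$ is smooth. Indeed, over a square-zero extension, $\cE$ lifts because $H^2$ vanishes on a curve. We can correct $D(\cE)$ by twisting with an infinitesimal line bundle, since $2$ is invertible. The section lifts because $H^1(\cE)=0$.

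\subsection{Rational points and rational curves}

\begin{lemma}\label{exist}
(i) If $Z_m(E)\neq\emptyset$, then $Z_{m+1}(E)\neq\emptyset$.

(ii) If ${\rm cd}(E)\leq1$ and $\mathcal B_E$ has index at most $2$, then $Z_m(E)\neq\emptyset$ for large $m$.
\end{lemma}

\begin{proof}
In the fibre of a half-module at a geometric point, the elements which do not generate it over $\Lambda$ have codimension at least $2$. At an unramified point, they are the $2\times4$ matrices of rank at most $1$. At a ramified point, the quotient by the radical is the sum of two nonisomorphic simple modules of dimension $2$, and an element generates unless one of its two components vanishes. So a globally generated half-module is generated over $\Lambda$ by a general section. Twisting by $\cL$ gives (i).

In (ii), there is a $\mathcal B_E$-module $M$ of reduced dimension $2$. The local description of $\Lambda_E$ shows that $M$ contains a half-module $\cE$. Replacing the completion $\cE_x$ by $g_x\cE_x$, with $g_x\in Q_x^\times$, multiplies $D(\cE)_x$ by $\Nrd(g_x)$. By \eqref{norms} we can arrange $D(\cE)\simeq\cO$. Now use $\cE\otimes\cL^m$ for large $m$.
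\end{proof}

\begin{prop}\label{connect}
If ${\rm cd}(E)\leq1$, any two points of $Z_m(E)$ are the images of $0$ and $1$ under a morphism from an open subset of $\A^1_E$ to $Z_m$.
\end{prop}

\begin{proof}
Let $(\cE_0,e_0)$ and $(\cE_1,e_1)$ be the two points. Identify their generic fibres with one module $M$. Its endomorphism algebra is a quaternion algebra $Q$ over $E(C)$.

We have $D(\cE_1)=hD(\cE_0)$ for some $h\in E(C)^\times$. As ${\rm cd}(E(C))\leq2$, the reduced norm of $Q$ is surjective \cite{MS82}. So after changing the identification, we may assume $D(\cE_1)=D(\cE_0)$ inside $D(M)$.

The two lattices differ at finitely many points $x$. At such a point, $\cE_{1,x}=g_x\cE_{0,x}$ with $g_x\in Q_x^\times$, and $\Nrd(g_x)$ is a unit. The automorphism group of $\cE_{0,x}$ is $\Lambda_x'^\times$. By \eqref{norms} we may therefore assume $\Nrd(g_x)=1$.

If $Q_x$ were a division algebra, $g_x$ would lie in $\Lambda_x'^\times$ and the lattices would agree at $x$. So $g_x\in\SL_2(\cK_x)$, and we can write $g_x=\prod_j(1+n_j)$ with each $n_j$ nilpotent. Put $g_x(s)=\prod_j(1+sn_j)$.

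Replacing each $\cE_{0,x}$ by $g_x(s)\cE_{0,x}$ defines a family $\cE_s$ of half-modules over $\A^1_E$. It goes from $\cE_0$ to $\cE_1$, and $D(\cE_s)$ is constant. Over a neighbourhood of $\{0,1\}$, the $\cE_s$ are globally generated with $H^1(\cE_s)=0$, and the spaces $H^0(\cE_s)$ form a vector bundle. Take a section of this bundle with values $e_0$ and $e_1$. It generates $\cE_s$ over a smaller neighbourhood of $\{0,1\}$.
\end{proof}

\begin{thm}\label{biquat}
The algebra $\mathcal B$ has index at most $2$ over $k(\mu_\infty)(C)$.
\end{thm}

\begin{proof}
By Tsen's theorem and Lemma \ref{exist}, $Z_m$ is nonempty for all $m\geq m_0$, for some $m_0$. By Proposition \ref{connect} over $\C$, the smooth variety $Z_m$ is geometrically irreducible and rationally connected. In particular $Z_{m_0}$ has $k_v$-points for almost all $v$.

Let $v$ be one of the remaining finite places. The field $k_v^{\rm nr}$ is $C_1$ \cite{La52}, so $k_v^{\rm nr}(C)$ is $C_2$. The Albert form of $\mathcal B$ is then isotropic over this field, so the index is at most $2$ there. By both parts of Lemma \ref{exist}, for large $m$ the variety $Z_m$ has points in every $k_v^{\rm nr}$.

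Together with Proposition \ref{connect}, this shows that a smooth projective compactification $Z$ of $Z^\circ=Z_m$ satisfies the hypotheses of Theorem \ref{mainC}. So $Z$ has a point of odd degree over $k(\mu_\infty)$. By the moving lemma for zero-cycles, so does $Z_m$. Hence $\mathcal B$ has index at most $2$ over an extension of odd degree of $k(\mu_\infty)(C)$. Such an extension does not change the index.
\end{proof}

\section{Quadratic forms and intersections of two quadrics}\label{sec6}

\begin{proof}[Proof of Theorem \ref{mainA}]
A biquaternion algebra over $\cK$ is defined over a subfield $k(C)$ as in \S\ref{sec5}, and $k(\mu_\infty)(C)\subset\cK$. By Theorem \ref{biquat}, the sum of two quaternion classes in $\Br(\cK)$ is a quaternion class. By Merkurjev's theorem, every class of period $2$ has index $2$.

If $\alpha$ has period $2^r$, split $2^{r-1}\alpha$ by a quadratic extension of $\cK$ and use induction on $r$. This proves (ii).

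Let $\phi$ be a nondegenerate form of rank $5$. The form $\phi\perp\langle-\det\phi\rangle$ is an Albert form, so it is isotropic by (ii). Hence $\phi$ represents $\det\phi$, and $\phi$ is a neighbour of a $3$-fold Pfister form (compare \cite[\S 4]{CT24}). That Pfister form is hyperbolic, since ${\rm cd}(\cK)\leq2$. So $\phi$ is isotropic.

Finally, suppose that $\cK$ is finitely generated over $\Qab$. It has a discrete valuation whose residue field is finite over $\Qab$, and this residue field contains a nonsquare. If $\pi$ is a unit lifting it and $t$ is a uniformiser, then $\langle1,-\pi,t,-\pi t\rangle$ is anisotropic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
Let $X$ be given by $f=g=0$, and put $E=k(\mu_\infty)$. The form $f+tg$ over $E(t)$ has at least $2r+5$ variables. By Theorem \ref{mainA}(i), it vanishes on a vector subspace of dimension $r+1$. By Amer's theorem (see \cite[\S 2.1]{CT24}), $f$ and $g$ vanish on a common subspace of dimension $r+1$ over $E$. This subspace is defined over some $k(\mu_N)$.
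\end{proof}

\begin{rmk}
Let $\pi\in k$ be a nonsquare in $k(\mu_\infty)$, for instance $\pi=\sqrt2$ with $k=\Q(\sqrt2)$. Take for $f+tg$ the orthogonal sum of $\langle1,-\pi,t,-\pi t\rangle$ and $r$ hyperbolic planes. Then $X\subset\P^{2r+3}$ contains no linear space of dimension $r$ over $k(\mu_\infty)$. So the bound in Theorem \ref{mainB} cannot be lowered.
\end{rmk}

\end{document}
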